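\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PSL}{{\rm PSL}(2,\mathbb{C})}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}

\begin{document}

\title[The universal theory of hyperbolic 3-manifold groups]{Discrete representations into ${\rm PSL}(2,\mathbb{C})$ and the universal theory of hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides whether a finite system of equations and inequations has a solution in the fundamental group of some orientable hyperbolic 3-manifold. Thus the universal theory of this class of groups is decidable. In particular, one can decide whether a finitely presented group has a discrete representation into $\PSL$ with torsion-free non-elementary image. The main step is an effective factorization theorem for such representations.
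\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The representations of a finitely presented group $G$ into $\PSL$ form an algebraic set, which can be computed from a presentation. The discrete ones are much harder to locate. This paper shows that one can nevertheless decide whether $G$ has a discrete torsion-free representation in which prescribed elements survive.

Throughout, a \emph{Kleinian group} is a \emph{torsion-free} discrete subgroup of $\PSL$, that is, the fundamental group of a complete orientable hyperbolic 3-manifold. Our main result is the following.

\begin{theorem}\label{main}
There is an algorithm that takes a finite system
\[
u_1(\bar x)=\dots=u_k(\bar x)=1,\qquad v_1(\bar x)\neq 1,\ \dots,\ v_l(\bar x)\neq 1
\]
of equations and inequations without constants, and decides whether it has a solution in some Kleinian group. If it does, then it has a solution in the fundamental group of a closed orientable hyperbolic 3-manifold, and the algorithm produces one.
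\end{theorem}

So the set of universal sentences true in all Kleinian groups is decidable, and it does not change if only closed manifolds are allowed.

\begin{corollary}\label{quotient}
There is an algorithm that decides whether a finitely presented group maps onto a non-elementary Kleinian group.
\end{corollary}

For a single group, theorems of this kind go back to Makanin \cite{Mak}, who treated free groups. Rips and Sela \cite{RS} solved equations in torsion-free hyperbolic groups, and Dahmani \cite{D09} decided the existential theory of toral relatively hyperbolic groups. This covers each finitely generated Kleinian group separately. In Theorem \ref{main} the target group is itself an unknown, and passing from a group to a class can destroy decidability. Every finite group has a decidable theory, but the universal theory of the class of finite groups is undecidable \cite{Sl}, and one cannot even decide whether a finitely presented group has a non-trivial finite quotient \cite{BW}.

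We pass from the class to finitely many groups by means of the following statement, a short form of Theorem \ref{factor}.

\begin{theorem}\label{short}
From a finite presentation of $G$ one can compute finitely many toral relatively hyperbolic groups $K_1,\dots,K_n$ such that every homomorphism from $G$ to a Kleinian group factors through some $K_i$. Each $K_i$ is discriminated by fundamental groups of closed hyperbolic 3-manifolds.
\end{theorem}

Several factorization theorems precede this one. Agol and Liu \cite{AL} showed that a homomorphism from $G$ to a hyperbolic 3-manifold group factors through a \emph{Dehn extension} of the complement of a sufficiently short geodesic. Liu \cite{Liu} deduced a finite factoring set for targets of bounded covolume. Liang \cite{Liang} obtained a finite factoring set for all discrete representations into ${\rm PSL}(2,\mathbb{R})$ and used it to build Makanin--Razborov diagrams. His proof runs the shortening argument along an ultrafilter and does not compute the factoring set. Groves, Hull and Liang \cite{GHL} proved that 3-manifold groups form an equationally Noetherian family. None of these results decides solvability over the class.

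Some restriction on the geometry is needed in Theorem \ref{main}. In the appendix we observe that the same problem for all closed orientable 3-manifolds is at least as hard as Hilbert's tenth problem over $\Q$, for which a negative solution has recently been announced \cite{OAI}. We do not treat discrete groups with torsion, and we obtain no bound on the running time.

The proof adapts several known ideas. The choice of a radius in Section \ref{s:templates} is a version of the pigeonhole argument behind the canonical representatives of \cite{RS}. Real algebraic geometry was used to rule out discrete representations by Manning \cite{Man} and by Groves, Manning and Wilton \cite{GMW}. The limits in Section \ref{s:forest} are in the spirit of J{\o}rgensen and Klein \cite{JK}, and the forest built there is related to the Groves--Manning--Wilton splitting described in \cite{Liang}. The abelian enlargements of cusps generalize the Dehn extensions of \cite{AL}.

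Section \ref{s:statement} contains the precise factorization theorem and the idea of its proof. The proof occupies Sections \ref{s:templates} to \ref{s:proof}. In Section \ref{s:applications} we deduce the results above.

\section{Statement of the factorization theorem}\label{s:statement}

Fix $0<\epsilon<1/10$, with $\cosh\epsilon$ rational, such that any two elements of a Kleinian group moving a common point by at most $\epsilon$ commute. Given a Kleinian group $\Gamma$, a point of $\HH$ is \emph{thin} if some non-trivial element moves it by less than $\epsilon$, and \emph{thick} otherwise. We use the following standard facts.

\begin{enumerate}
\item[(F1)] If $c\in\PSL$ and $c^2\ne1$, then the centralizer $Z(c)$ is abelian and connected. Its orbits in $\HH$ are the level sets of $x\mapsto d(x,cx)$.
\item[(F2)] A maximal abelian subgroup of a non-trivial Kleinian group is malnormal. It is loxodromic and cyclic, or parabolic of rank one or two. Distinct maximal abelian subgroups have no common fixed point at infinity.
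\item[(F3)] The components of the thin set, or \emph{thin components}, form a locally finite family of open tubes and horoballs. The stabilizer of a thin component $\mc T$ is maximal abelian, and contains an element $c$ with $\partial\mc T=\{x: d(x,cx)=\epsilon\}$. In particular the thick set is non-empty, closed and connected.
\end{enumerate}

We also use Thurston's hyperbolization theorem in this form (see \cite{Kap}). Let $N$ be a compact orientable irreducible 3-manifold with non-empty boundary, or a closed Haken manifold. Suppose that $N$ is not the twisted $I$-bundle over the Klein bottle and that every $\Z^2$ in $\pi_1N$ is conjugate into a boundary torus. Then the interior of $N$ has a geometrically finite hyperbolic structure whose cusps all come from boundary tori.

\begin{definition}\label{model}
A \emph{model} is a group $K=K_0*F$, where $F$ is free of finite rank and $K_0$ is obtained from $\pi_1N$ by amalgamating groups $A_1,\dots,A_k$ along subgroups $C_1,\dots,C_k$, subject to the following conditions.
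\begin{enumerate}
\item $N$ is a compact connected orientable 3-manifold with hyperbolic interior and non-abelian fundamental group.
\item The $C_j$ are pairwise non-conjugate maximal abelian subgroups of $\pi_1N$. They consist of the groups of all boundary tori, together with some cyclic groups.
\item $A_j$ is a finitely generated free abelian group containing $C_j$. If $C_j\cong\Z^2$, the torsion subgroup of $A_j/C_j$ is cyclic. If $C_j\cong\Z$, then $A_j/C_j$ is non-trivial and torsion-free.
\end{enumerate}
\end{definition}

\begin{theorem}\label{factor}
There is an algorithm that, given a finite presentation of a group $G$, outputs finitely many models with the following property. Every homomorphism from $G$ to a Kleinian group $\Gamma$ is a composition $G\to K\to\Gamma$, where $K$ is one of these models.
\end{theorem}

A group is \emph{toral relatively hyperbolic} if it is torsion-free and hyperbolic relative to finitely many finitely generated abelian subgroups. In such a group, centralizers of non-trivial elements are abelian. We quote the following from \cite{D08,D09}; see also \cite{DG}.

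\begin{theorem}[Dahmani]\label{dahmani}
\begin{enumerate}
\item There is an algorithm that, given a finite presentation of a torsion-free group, halts if and only if the group is toral relatively hyperbolic.
\item There is an algorithm that, given a finite presentation of a toral relatively hyperbolic group and a finite system of equations and inequations, decides whether the system has a solution in the group.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{enumerate}
In a model, $K_0$ is hyperbolic relative to $A_1,\dots,A_k$, and $K$ is toral relatively hyperbolic. Models, with finite presentations, can be recursively enumerated.
\end{lemma}

\begin{proof}
By hyperbolization, $\pi_1N$ is hyperbolic relative to the torus groups. The cyclic $C_j$ may be added to the peripheral structure \cite{O06}. Amalgamating $A_j$ along the peripheral subgroup $C_j$ gives a relatively hyperbolic group with $A_j$ in place of $C_j$ \cite[Theorem 0.1]{D03}. This proves the first sentence.

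Condition (1) is decidable for triangulated manifolds, by geometrization and normal surface theory \cite{JT,Man,AFW}. Enumerate all data satisfying (1) and (3) in which the $C_j$ are the boundary torus groups and some infinite cyclic subgroups. The resulting group $K$ is torsion-free. Keep the data for which the algorithm of Theorem \ref{dahmani}(1) halts. Every model is kept.

Conversely, suppose that $K$ is toral relatively hyperbolic and that $C_j$ is cyclic. An element of $A_j\setminus C_j$ fixes only one vertex of the Bass--Serre tree, so its centralizer is $A_j$. Since centralizers are abelian, $A_j$ is also the centralizer of $C_j$. Hence $C_j$ is maximal abelian in $\pi_1N$ and is not conjugate to another $C_i$. So (2) holds.
\end{proof}

Theorem \ref{factor} is proved in two steps, linked by the next definition.

\begin{definition}
A \emph{template} consists of a finite oriented graph $Y$, a labelling of each edge as \emph{short} or \emph{thin}, an integer $D_0$, and a finite set $\mc R$ of closed edge paths. Its group is $U=\langle\text{edges of }Y\mid\mc R\rangle$.

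A homomorphism $\sigma$ from $U$ to a Kleinian group is \emph{geometric} if there are thick points $x_s$, one for each vertex $s$, such that for every edge $e$ from $s$ to $t$:
\begin{itemize}
\item if $e$ is short, then $\cosh d(x_s,\sigma(e)x_t)\le D_0$;
\item if $e$ is thin, then $x_s$ and $\sigma(e)x_t$ lie on the boundary of one thin component.
\end{itemize}
\end{definition}

\begin{proposition}\label{step1}
From a finite presentation of $G$ one can compute finitely many templates with the following property. Every homomorphism from $G$ to a Kleinian group $\Gamma$ is a composition $G\to U*F\to\Gamma$, where $U$ is the group of one of these templates, $F$ is free, and $U\to\Gamma$ is geometric.
\end{proposition}

\begin{proposition}\label{step2}
From a template one can compute finitely many models such that every geometric homomorphism $U\to\Gamma$ factors through one of them.
\end{proposition}

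Here is the idea. The relators of $G$ give geodesic triangles in $\HH$, whose sides converge exponentially away from the centres. We record the sides as words in such a way that the converging parts cancel exactly. What remains near the centres has bounded size apart from excursions into thin components, and forms a template.

For the second step, we list infinitely many semi-algebraic conditions that geometric homomorphisms satisfy. Factoring through a given model by given formulas is also semi-algebraic. So Tarski's algorithm can test whether finitely many of the conditions force one of finitely many factorizations. The point is to prove that this test eventually succeeds. If it does not, we get a sequence of representations, not necessarily discrete, that satisfy more and more of the conditions. We show that their limit acts on a forest, and we assemble the vertex groups of this action into a 3-manifold. That produces a model through which almost all terms of the sequence factor, a contradiction.

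\section{Templates of bounded size}\label{s:templates}

This section proves Proposition \ref{step1}. After adding generators, we may assume that $G$ has $T$ relators, each of length three. Put
\[
m=3T+1,\qquad r_0=20^{-m^2-1}\epsilon,
\]
and choose an integer $D$ with $e^D\ge 100m/r_0^2$.

Let $\rho\colon G\to\Gamma$ be a homomorphism to a Kleinian group, and fix a thick point $o$. A relator $z_1z_2z_3$ gives a geodesic triangle with vertices $o$, $\rho(z_1)o$, $\rho(z_1z_2)o$. Its sides are translates of segments $[o,\rho(z)o]$ with $z$ a generator.

At a corner $\kappa$ of such a triangle, let $p$ be the vertex, $\theta$ the angle, and $\ell$ the Gromov product of the other two vertices at $p$. Let $\alpha,\beta$ be the two sides, parametrized by arc length from $p$. The inscribed circle touches them at $\alpha(\ell)$ and $\beta(\ell)$. We have
\[
\sinh\big(\tfrac12 d(\alpha(t),\beta(t))\big)=\sinh t\,\sin(\theta/2).
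\]
Also $\sinh\ell\,\tan(\theta/2)$ is the hyperbolic tangent of the inradius, which is at most $1/2$. Therefore
\begin{equation}\label{converge}
d(\alpha(t),\beta(t))\le e^{t-\ell}\qquad(0\le t\le\ell).
\end{equation}
Call $\kappa$ \emph{long} if $\ell>D$. For a long corner, let $t_\kappa$ be the largest $t\in[0,\ell-D]$ such that $\alpha(t)$ is thick, and put $q_\kappa=\alpha(t_\kappa)$.

\begin{lemma}\label{gates}
There are $r\in[r_0,\epsilon/400]$ and a $\Gamma$-invariant set $V\ni o$ of thick points, with at most $m$ orbits, such that distinct points of $V$ are more than $20r$ apart and every $q_\kappa$ is within $r$ of $V$.
\end{lemma}

\begin{proof}
The images of $o$ and the $q_\kappa$ in $\HH/\Gamma$ determine fewer than $m^2$ distances. So for some $r=20^{-j}\epsilon$ with $2\le j\le m^2+1$, none of these distances lies in $(r,20r]$. Being within distance $r$ is then an equivalence relation on these points. Choose one point from each class, including the image of $o$, and let $V$ be the preimage of the chosen points. Distinct points in one orbit are at least $\epsilon$ apart, since they are thick.
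\end{proof}

We call the points of $V$ \emph{gates}. Given $\eta\in[2r,3r]$, say that a gate is \emph{on} a segment if its distance to the segment is at most $\eta$. The projections of distinct gates on a segment are more than $14r$ apart. Hence their order along the segment agrees with the order of their distances from its initial point. For a side of a triangle, the first and last gates are its endpoints.

\begin{lemma}\label{radius}
One can choose $\eta$ so that, at every long corner, a gate $v$ with $d(p,v)\le\ell-D+r$ is on $\alpha$ if and only if it is on $\beta$.
\end{lemma}

\begin{proof}
Fix a long corner. Call a gate $v$ relevant if it is within $3r$ of $\alpha(t_v)$ or $\beta(t_v)$ for some $t_v\le\ell-D+1$. Every gate on $\alpha$ or $\beta$ with $d(p,v)\le\ell-D+r$ is relevant.

By \eqref{converge}, a relevant gate is within $1/4$ of both $\alpha(t_v)$ and $\beta(t_v)$. So its nearest points on the two sides have parameters at most $t_v+1\le\ell$. Applying \eqref{converge} at these parameters gives
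\[
|d(v,\alpha)-d(v,\beta)|\le e^{t_v+1-\ell}.
\]
At most $2/r$ relevant gates have $t_v$ in a given unit interval. The closed intervals with endpoints $d(v,\alpha)$ and $d(v,\beta)$ therefore have total length at most
\[
\frac2r\sum_{k\ge0}e^{2-D-k}\le \frac{24e^{-D}}r .
\]
Summing over at most $3T$ corners gives less than $r$, by the choice of $D$. Take $\eta\in[2r,3r]$ outside all these intervals.
\end{proof}

Fix such an $\eta$. For a long corner, let $v_\kappa$ be the last gate on $\alpha$ with $d(p,v_\kappa)\le\ell-D+r$. For any other corner, let $v_\kappa=p$. In both cases $\alpha$ and $\beta$ carry the same sequence of gates from $p$ up to $v_\kappa$.

On the side from a corner $\kappa$ to a corner $\kappa'$, the gate $v_\kappa$ comes no later than $v_{\kappa'}$. This is clear if one of the corners is not long. Otherwise the two gates lie on opposite sides of the point of contact with the inscribed circle. The gates on this side from $v_\kappa$ to $v_{\kappa'}$, inclusive, are its \emph{middle gates}.

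\begin{lemma}\label{middle}
Each side has at most $D/r_0+2$ middle gates. Any two middle gates of a triangle are joined by a sequence of thick points with at most five steps. Each step either has length at most $2D+4$ or joins two boundary points of one thin component.
\end{lemma}

\begin{proof}
A gate strictly between $v_\kappa$ and $v_{\kappa'}$ projects within $D+3r$ of the point of contact on that side. Since projections are more than $14r$ apart, there are at most $D/r_0$ such gates.

Let $B$ be the closed ball of radius $D+2$ about one point of contact. By \eqref{converge} the three points of contact are within distance $1$ of each other. So $B$ contains the gates just counted, and it contains $v_\kappa$ if $\kappa$ is not long.

Suppose $\kappa$ is long. The gate within $r$ of $q_\kappa$ is on $\alpha$ and comes no later than $v_\kappa$. Hence $v_\kappa$ is within $7r$ of $\alpha([t_\kappa,\ell-D])$. If $t_\kappa=\ell-D$, then $v_\kappa\in B$. Otherwise $\alpha((t_\kappa,\ell-D])$ lies in one thin component, and this component meets $B$.

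Thus every middle gate either lies in $B$, or is within distance $1$ of a boundary point of a thin component meeting $B$. If $B$ is contained in a thin component, then all middle gates are within distance $1$ of its boundary, and three steps suffice. If not, every thin component meeting $B$ has a boundary point in $B$. Each middle gate is then joined to a thick point of $B$ in at most two steps, and any two thick points of $B$ are joined in one step.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
Form a graph on $V$ by joining consecutive gates on all translates of the segments $[o,\rho(z)o]$. The group $\Gamma$ acts freely on this graph, and without inversions because it is torsion-free. Choose orbit representatives $V_0\ni o$ for $V$. Label an oriented edge of the quotient graph by $\gamma\in\Gamma$ if it has a lift from a point of $V_0$ to a point of $\gamma V_0$. The gates on $[o,\rho(z)o]$ give an edge path $w_z$ in the quotient, and the product of its labels is $\rho(z)$.

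For a relator $z_1z_2z_3$, the word $w_{z_1}w_{z_2}w_{z_3}$ is freely equal to a conjugate of the closed path through the middle gates of the triangle. This \emph{middle path} is closed already in $\HH$, so the product of its labels is trivial. Call an edge of the quotient \emph{central} if it occurs in some middle path. Then $z\mapsto w_z$ gives a factorization of $\rho$ through
\[
\langle\text{central edges}\mid\text{middle paths}\rangle*F,
\]
where $F$ is free on the other edges.

Each central edge has a lift from some $v\in V_0$ to some $\gamma v'$ with $v'\in V_0$. Join $v$ to $\gamma v'$ by a sequence of steps as in Lemma \ref{middle}, and subdivide the edge accordingly. Label the last new edge by $\gamma$ and the others by $1$. Let $Y$ be the union of $V_0$ and the subdivided central edges, and let $\mc R$ consist of the subdivided middle paths. Declare each edge short or thin according to the type of its step, and put $D_0=3^{2D+4}$.

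The labels define a geometric homomorphism $U\to\Gamma$, and $\rho$ factors through $U*F$. By Lemmas \ref{gates} and \ref{middle}, the size of this template is bounded by a computable function of $T$. The algorithm outputs all templates up to that size with this $D_0$.
\end{proof}

\section{Configurations}\label{s:config}

From now until the end of the proof of Proposition \ref{step2}, we fix a template. Let $\Phi$ be the free group on the following symbols: the edges $e$ of $Y$, two symbols $c_e,a_e$ for each thin edge, and a symbol $m_{st}$ for each ordered pair of vertices.

A \emph{configuration} is a homomorphism $\sigma\colon\Phi\to\PSL$ together with points $x_s\in\HH$ indexed by the vertices. We do not ask that $\sigma$ be discrete. For an edge $e$ from $s$ to $t$, write $y_e=\sigma(e)x_t$. For an integer $R\ge2$, let
\[
B(x,R)=\{y:\cosh d(x,y)<R\},
\]
and let $\bar B(x,R)$ be its closure. We consider the following conditions on a configuration.

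\begin{enumerate}
\item[(C1)] $\sigma$ kills $\mc R$. For a short edge $e$ starting at $s$, we have $\cosh d(x_s,y_e)\le D_0$. For a thin edge $e$ starting at $s$, the element $\sigma(c_e)$ commutes with $\sigma(a_e)$ and moves both $x_s$ and $y_e$ by exactly $\epsilon$.

\item[(C2)] For $h\in\Phi$ and a vertex $s$: either $\sigma(h)=1$ or $d(x_s,\sigma(h)x_s)\ge\epsilon$.

\item[(C3)] For $g,h\in\Phi$ and $k\ge1$: if $\sigma(h)\ne1$, then $\sigma(h)^k\ne1$; and if $\sigma(h)\ne 1$ commutes with $\sigma(ghg^{-1})$, then it commutes with $\sigma(g)$.

\item[(C4)] For a thin edge $e$ starting at $s$, an integer $R\ge2$, and a finite set $H\subset\Phi$: suppose that $\sigma(H)$ commutes with $\sigma(c_e)$, and that every point of $\bar B(x_s,R)$ which $\sigma(c_e)$ moves by exactly $\epsilon$ lies in $\sigma(H)B(x_s,R)$. Then $\sigma(a_e)y_e\in B(x_s,R)$.

\item[(C5)] For vertices $s,t$, an integer $R\ge2$, and a finite set $H\subset\Phi$: suppose that every point of $\bar B(x_s,R)$ either lies in $\sigma(H)B(x_s,R)$ or is moved less than $\epsilon$ by a non-trivial element of $\sigma(H)$. Then $\sigma(m_{st})x_t\in B(x_s,R)$.
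\end{enumerate}

Identify $\PSL$ with ${\rm SO}^+(3,1)$ acting on the hyperboloid. Each instance of these conditions is then a first-order formula over the ordered field $\mathbb R$, with rational coefficients, in the coordinates of the configuration. Fix a recursive enumeration of all the instances.

\begin{lemma}\label{genuine}
Every geometric homomorphism $U\to\Gamma$ comes from a configuration with $\sigma(\Phi)\subset\Gamma$ that satisfies all the conditions.
\end{lemma}

\begin{proof}
Keep the given points $x_s$ and elements $\sigma(e)$. For a thin edge $e$ starting at $s$, let $\mc T$ be the corresponding thin component and $A$ its stabilizer. Choose $\sigma(c_e)\in A$ as in (F3). Choose $\sigma(a_e)\in A$ to minimize $d(x_s,\sigma(a_e)y_e)$, and $\sigma(m_{st})\in\Gamma$ to minimize $d(x_s,\sigma(m_{st})x_t)$. Then (C1)--(C3) hold.

The hypothesis of (C4) gives
\[
\partial\mc T\cap A\bar B(x_s,R)=\partial\mc T\cap AB(x_s,R).
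\]
This set is non-empty, closed and open in the connected set $\partial\mc T$, so it contains $y_e$. The conclusion follows from the choice of $\sigma(a_e)$. The same argument proves (C5), with the thick set and $\Gamma$ in place of $\partial\mc T$ and $A$.
\end{proof}

A \emph{certificate} consists of a model $K$, a homomorphism $\varphi\colon U\to K$, and an element of $\Phi$ for each generator of $K$. A configuration \emph{obeys} the certificate if the images of these elements under $\sigma$ define a homomorphism $\psi\colon K\to\PSL$ with $\psi\varphi(e)=\sigma(e)$ for every edge $e$. This is a finite list of polynomial equations. By Lemma \ref{enumerate}, certificates can be recursively enumerated; fix an enumeration.

\begin{proposition}\label{halts}
For some $i$, every configuration that satisfies the first $i$ conditions obeys one of the first $i$ certificates.
\end{proposition}

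We prove this in the next two sections.

\section{The forest $\Theta$}\label{s:forest}

Suppose that Proposition \ref{halts} fails. For each $i$, choose a configuration $(\sigma_i,x^i_s)$ that satisfies the first $i$ conditions and obeys none of the first $i$ certificates. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. All limits are taken along $\omega$.

Let $L$ be the image of $\Phi$ in the ultrapower of $\PSL$. We denote the image of a symbol by the same letter. The group $L$ acts on the ultrapower of $\HH$, which contains the points $x_s=(x^i_s)$ and $y_e$. By (C3) and (F1), $L$ is torsion-free, and its maximal abelian subgroups are malnormal and are the centralizers of non-trivial elements.

Two points of the ultrapower are at \emph{finite distance} if their distances are bounded $\omega$-almost surely. The classes of this equivalence relation are called \emph{galaxies}. Let $X_s$ be the galaxy of $x_s$, and let $\mc X$ be the set of $L$-translates of the $X_s$.

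Let $X\in\mc X$ have stabilizer $L_X$, and let $x\in X$ be a translate of some $x_s$. Conjugate the configurations so that $x$ is a constant sequence. Every $h\in L_X$ then has a limit $\bar h\in\PSL$. By (C2), if $h\neq1$ then $\bar h$ moves $x$ by at least $\epsilon$. So $h\mapsto\bar h$ identifies $L_X$ with a Kleinian group. Words such as ``parabolic'' and ``lattice'', applied to $L_X$, refer to this identification. It is well defined up to conjugacy.

For a thin edge $e$ starting at $s$, consider the triple
\[
\big(X_s,\ Z_L(c_e),\ \text{the galaxy of }y_e\big).
\]
The $L$-translates of these triples are called \emph{bridges}. For a maximal abelian subgroup $A$ of $L$, let $\sim_A$ be the equivalence relation on $\mc X$ generated by $X\sim_A aX$ for $a\in A$, and by $X\sim_A X'$ for bridges $(X,A,X')$.

An \emph{abelian vertex} is a pair $(A,\mc O)$, where $\mc O$ is a class of $\sim_A$ containing the ends of a bridge with middle term $A$. Let $\Theta$ be the bipartite graph on $\mc X$ and the abelian vertices in which $(A,\mc O)$ is joined to each $X\in\mc O$.

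The group $L$ acts on $\Theta$. Every edge comes from an end of a bridge, so the quotient is finite. By malnormality, the stabilizer of $(A,\mc O)$ is $A$. The stabilizer of its edge to $X$ is $A\cap L_X$.

\begin{lemma}\label{edges}
Let $(A,\mc O)$ be an abelian vertex. The group $C=A\cap L_X$ is independent of $X\in\mc O$. It is non-trivial and maximal abelian in each $L_X$, and its type in the sense of {\rm (F2)} is independent of $X$. Moreover:
\begin{enumerate}
\item If $C$ is loxodromic or has rank two, then $\mc O$ is a single $A$-orbit.
\item If $C$ is loxodromic, then $A/C$ is torsion-free.
\item If $C$ is parabolic, then every finite subgroup of $A/C$ is cyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the bridge of a thin edge $e$ starting at $s$. By (C1) and (F1), we have $y_e=zx_s$ for some $z$ in the centralizer of $c_e$ in the ultrapower of $\PSL$. This centralizer is abelian and contains $A=Z_L(c_e)$. So an element of $A$ moves $x_s$ a finite distance exactly when it moves $y_e$ a finite distance, and its limits at the two points are conjugate. The same holds for translates of this bridge, and for two galaxies related by an element of $A$. This proves the independence statements. The group $C$ is non-trivial because it contains a conjugate of some $c_e$, and it is the centralizer of that element in $L_X$.

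(1) It suffices to show that the two ends of a bridge with middle term $A$ lie in one $A$-orbit. After translating, we may take the bridge of $e$ as above. The limit of $C$ acts cocompactly on
\[
S=\{y\in\HH: d(y,\bar c_ey)=\epsilon\}.
\]
So there are $R$ and a finite set $H\subset C$ such that $\bar HB(x_s,R)$ covers the compact set $S\cap\bar B(x_s,R)$. Lift $H$ to $\Phi$. The hypothesis of (C4) then holds $\omega$-almost surely, since a limit of points violating it would be an uncovered point of $S\cap \bar B(x_s,R)$. Hence $a_ey_e\in X_s$, as required.

(2) and (3). Let $\hat C$ be the group of all $a\in A$ with $a^k\in C$ for some $k\geq1$. Fix $x\in X\in\mc O$ and $1\neq c\in C$. If $\sigma_i(c)$ is parabolic $\omega$-almost surely, then $a$ moves $x$ no more than $a^k$ does, so $\hat C=C$.

Otherwise $\sigma_i(c)$ has an axis; let $r_i$ be its distance from $x^i$. For $a\in A$, the element $\sigma_i(a)$ translates along this axis by some $\lambda_i$ and rotates about it by some $\theta_i\in(-\pi,\pi]$. Its displacement $d_i$ at $x^i$ satisfies
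\begin{equation}\label{displacement}
\sinh^2(d_i/2)=\cosh^2 r_i\,\sinh^2(\lambda_i/2)+\sinh^2 r_i\,\sin^2(\theta_i/2).
\end{equation}
If $C$ is loxodromic, then \eqref{displacement} applied to $c$ shows that $r_i$ is bounded. For $a\in\hat C$ the numbers $\lambda_i$ are bounded too, so $a\in C$. This proves (2).

If $C$ is parabolic, consider the homomorphism $\hat C\to\mathbb R/2\pi\Z$ given by $a\mapsto\lim\theta_i$. It kills $C$, because the squared traces of elements of $C$ tend to $4$. Conversely, if $\lim\theta_i=0$, then \eqref{displacement} shows that $a$ moves $x$ no more than $a^k$ does, so $a\in C$. Thus $\hat C/C$ embeds in the circle, which proves (3).
\end{proof}

An edge of $\Theta$ at a galaxy $X$ is determined by its stabilizer $C$: this determines $A$, and $X$ determines the class $\mc O$. So distinct edges at $X$ have distinct maximal abelian subgroups of $L_X$ as stabilizers. Edges in distinct $L_X$-orbits have non-conjugate stabilizers.

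\begin{lemma}\label{forest}
$\Theta$ is a forest.
\end{lemma}

\begin{proof}
Suppose that an embedded cycle passes successively through galaxies $X_1,\dots,X_k$, indexed modulo $k$. Let $C_j$ be the edge group at the abelian vertex between $X_j$ and $X_{j+1}$. Choose $p_j\in X_j$, and consider the closed polygons in $\HH$ with vertices $p^i_1,\dots,p^i_k$. Their side lengths tend to infinity.

A non-trivial element of $C_j$ moves both $p_j$ and $p_{j+1}$ a finite distance. By convexity, its displacement is bounded along the side joining them. Seen from $p_j$, this side therefore converges to a ray ending at a fixed point of $C_j$. Likewise, the side from $p_j$ to $p_{j-1}$ converges to a ray ending at a fixed point of $C_{j-1}$.

These are distinct maximal abelian subgroups of $L_{X_j}$, so the two rays are distinct by (F2). Hence every angle of the polygon has a positive limit. But a broken geodesic in $\HH$ with angles bounded below and sufficiently long segments is not closed.
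\end{proof}

\begin{lemma}\label{lattice}
If some $L_X$ is a lattice, then $\mc X$ is a single $L$-orbit.
\end{lemma}

\begin{proof}
We may assume $X=X_s$. A lattice acts cocompactly on its thick set. So for some $R$, every point of $\HH$ either lies in $\bar hB(x_s,R)$ for some $h\in L_X$, or is moved less than $\epsilon$ by $\bar h$ for some $1\ne h\in L_X$. These are open conditions, so finitely many $h$ suffice on $\bar B(x_s,R)$. As in Lemma \ref{edges}(1), the hypothesis of (C5) holds $\omega$-almost surely. Hence $m_{st}X_t=X_s$ for every $t$.
\end{proof}

\section{Proof of Theorem \ref{factor}}\label{s:proof}

\begin{proof}[Proof of Proposition \ref{halts}]
We keep the notation of Section \ref{s:forest}. We will find a model $K$ and homomorphisms $U\to K\to L$ whose composition sends each edge $e$ to $e\in L$. Choosing lifts to $\Phi$ of the images of the generators of $K$ then gives a certificate. Obeying it amounts to finitely many identities, and these hold in $L$. So $\omega$-almost every configuration obeys it, contrary to their choice.

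\medskip
\emph{Step 1: a graph of groups.}
Let $\Theta_1,\dots,\Theta_n$ represent the $L$-orbits of components of $\Theta$, and let $L_j$ be the stabilizer of $\Theta_j$. For each vertex $s$ of $Y$, choose $k_s\in L$ that moves $X_s$ into one of the $\Theta_j$.

If $e$ is an edge from $s$ to $t$, then $X_s$ and $eX_t$ are equal or are the ends of a bridge. So they lie in one component. Therefore $k_sX_s$ and $k_tX_t$ lie in the same $\Theta_j$, and $g_e=k_sek_t^{-1}$ belongs to $L_j$.

By Lemma \ref{forest}, $L_j$ is the fundamental group of a finite graph of groups. Its edge groups are finitely generated by Lemma \ref{edges}. Replace the vertex groups by finitely generated subgroups containing the incident edge groups, large enough that the resulting subgroups $L'_j\le L_j$ contain all the $g_e$.

Let $F$ be free on letters $f_s$, one for each vertex of $Y$, and put
\[
P=L'_1*\dots*L'_n*F.
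\]
The assignment $e\mapsto f_s^{-1}g_ef_t$ defines a homomorphism $U\to P$. Indeed, each element of $\mc R$ is a closed path that is trivial in $L$, so it maps to a conjugate of a trivial product in a single $L'_j$. The inclusions and $f_s\mapsto k_s$ define a homomorphism $P\to L$, and the composition $U\to L$ is the required one. It remains to exhibit $P$ as a retract of a model.

Let $\mathbb G$ be the disjoint union of the graphs of groups for the $L'_j$. It has Kleinian vertex groups $\Gamma_v$ and free abelian vertex groups $A_w$, all finitely generated. All edges at $w$ have the same group $C_w\le A_w$. The edge groups at $v$ are pairwise non-conjugate maximal abelian subgroups of $\Gamma_v$. By Lemma \ref{edges}(1), $w$ has valence one unless $C_w$ is parabolic of rank one.

\medskip
\emph{Step 2: the manifold.}
By the relative core theorem \cite{McC}, $\Gamma_v$ is the fundamental group of a compact orientable irreducible 3-manifold $N_v$ with the following structure. The conjugacy classes of maximal parabolic subgroups correspond to disjoint incompressible \emph{cusp annuli} and \emph{cusp tori} in $\partial N_v$. The cusp tori make up all of $\partial N_v$ only if $\Gamma_v$ is a lattice.

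Suppose some $\Gamma_v$ is a lattice. Then so is the discrete group $L_X$ containing it. By Lemma \ref{lattice}, $v$ is the only Kleinian vertex, and it has no rank one cusps. In this case put $N=N_v$.

Now suppose that no $\Gamma_v$ is a lattice. For each $w$ with $C_w$ parabolic of rank one, take a copy of $T^2\times[0,1]$ with fundamental group $C_w\times\langle b_w\rangle$. In $T^2\times\{0\}$ choose disjoint parallel annuli with group $C_w$, one for each edge at $w$. Glue them to the corresponding cusp annuli, matching the generators of $C_w$. The transverse directions can be chosen so that the result is orientable.

Each resulting component has boundary points outside the cusp tori and the tori $T^2\times\{1\}$. Attach 1-handles near such points so as to join all the components, and one extra handlebody of genus two, in a tree pattern. Call the result $N$. It is irreducible, being glued from irreducible pieces along incompressible annuli and discs. It has non-empty boundary, and $\pi_1N$ has a free factor of rank two.

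Consider the Bass--Serre tree of this decomposition of $N$. No non-trivial element fixes two edges at a Kleinian vertex, by (F2). So the fixed set of a non-trivial element has diameter at most two. It follows that every subgroup isomorphic to $\Z^2$ fixes a vertex. It is therefore conjugate into a cusp torus or into some $T^2\times\{1\}$, and these are boundary tori of $N$. By hyperbolization, the interior of $N$ is hyperbolic.

\medskip
\emph{Step 3: the model.}
Enlarge $\pi_1N$ as follows.
\begin{itemize}
\item If $C_w$ is parabolic of rank one, amalgamate $A_w\times\langle b_w\rangle$ along the torus group $C_w\times\langle b_w\rangle$.
\item If $C_w$ has rank two, amalgamate $A_w$ along the torus group $C_w$.
\item If $C_w$ is loxodromic and $A_w\ne C_w$, amalgamate $A_w$ along $C_w$.
\end{itemize}
At every remaining boundary torus make no enlargement. Call the result $K_0$, and put $K=K_0*F$.

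The tori used for different $w$ are distinct boundary components of $N$. A non-trivial element of a loxodromic $C_w\le\Gamma_v$ fixes only one vertex of the tree in Step 2, since the edge groups of that tree are parabolic or trivial. So the loxodromic $C_w$ are still maximal abelian and pairwise non-conjugate in $\pi_1N$. Together with parts (2) and (3) of Lemma \ref{edges}, this shows that $K$ is a model.

By construction, $K$ is obtained from $P$ by replacing some vertex groups $A_w$ by $A_w\times\langle b_w\rangle$, and possibly adding a free factor. Killing the $b_w$ and this factor retracts $K$ onto $P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step2}]
For each $i$, the statement in Proposition \ref{halts} is a first-order sentence about the real field. It is therefore decidable \cite{Tar}. Test $i=1,2,\dots$ until the sentence is true, and output the models of the first $i$ certificates.

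By Lemma \ref{genuine}, a geometric homomorphism $U\to\Gamma$ comes from a configuration with values in $\Gamma$ that obeys one of these certificates. The resulting homomorphism $\psi$ takes values in $\sigma(\Phi)\subset\Gamma$, so it gives the required factorization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
Propositions \ref{step1} and \ref{step2} give a computable finite list of models $K$ such that every $\rho\colon G\to\Gamma$ factors through some $K*F$ with $F$ free. It remains to bound the rank of $F$.

Suppose $G$ has $n$ generators, and let $H$ be its image in $K*F$. By the theorems of Kurosh and Grushko,
\[
H=g_1H_1g_1^{-1}*\dots*g_aH_ag_a^{-1}*F_b,
\]
with $H_j\le K$ and $a+b\le n$. Let $t_1,\dots,t_n$ be a basis of $F_n$. Map $H$ to $K*F_n$ by sending $g_jhg_j^{-1}$ to $t_jht_j^{-1}$, and a basis of $F_b$ to $t_{a+1},\dots,t_{a+b}$. The inclusion $H\to K*F$ factors through this map. Hence $\rho$ factors through $K*F_n$, which is again a model.
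\end{proof}

\section{The universal theory of Kleinian groups}\label{s:applications}

Let $\mc H$ be the class of fundamental groups of closed orientable hyperbolic 3-manifolds. A group is \emph{discriminated} by a class if each of its finite subsets maps injectively under some homomorphism to a member of the class.

We need two Dehn filling theorems.

\emph{Algebraic filling} \cite[Theorem 1.1]{O07}. Let $K_0$ be hyperbolic relative to $A_1,\dots,A_k$, and let $S\subset K_0$ be finite. There is a finite set of non-trivial elements such that, if the subgroups $B_j\lhd A_j$ avoid this set, then the quotient by the normal closure of the $B_j$ is injective on $S$.

\emph{Geometric filling} (Thurston, Bonahon--Otal \cite{BO}, Comar \cite{Com}; see the statement in \cite{AC}). Let the interior of a compact orientable 3-manifold $N$ have a non-elementary geometrically finite hyperbolic structure whose cusps all have rank two. Fill the boundary tori along a sequence of slopes that tend to infinity on each torus. Then all but finitely many of the filled manifolds have hyperbolic interior.

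\begin{proposition}\label{residual}
Every model is discriminated by $\mc H$.
\end{proposition}

\begin{proof}
Let $K=K_0*F$ be as in Definition \ref{model}. By condition (3), each $A_j$ has a basis $e_0,e_1,\dots$ such that $C_j=\langle e_0\rangle$ or $C_j=\langle de_0,e_1\rangle$ for some $d\ge1$. For a large prime $p$, define $\theta_j\colon A_j\to\Z$ by $\theta_j(e_i)=p^i$. Then $\theta_j(C_j)=\Z$, and any given non-zero element of $A_j$ lies outside $\ker\theta_j$ once $p$ is large.

If $C_j$ is cyclic, it meets $\ker\theta_j$ trivially. If it is a torus group, it meets $\ker\theta_j$ in the slope $(p,-d)$ with respect to the basis $de_0,e_1$. Since $\theta_j(C_j)=\theta_j(A_j)$, the quotient of $K_0$ by all the $\ker\theta_j$ is $\pi_1N_p$, where $N_p$ is the Dehn filling of $N$ along these slopes.

By Lemma \ref{enumerate} and the two filling theorems, for large $p$ the map $K_0\to\pi_1N_p$ is injective on a given finite set, and $N_p$ has hyperbolic interior. It has no boundary tori. By normal forms in free products, the groups $\pi_1N_p*F$ discriminate $K$.

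Next we embed $\pi_1N_p*F$ in $\Gamma*F'$, with $\Gamma\in\mc H$ and $F'$ free of finite rank. There is nothing to do if $N_p$ is closed. Otherwise cut $N_p$ along discs. This writes $\pi_1N_p$ as the free product of a free group and groups $\pi_1M_1,\dots,\pi_1M_r$, where each $M_j$ is irreducible, has incompressible boundary with components of genus at least two, and has no $\Z^2$ in its fundamental group. If $r=0$, any $\Gamma\in\mc H$ will do.

If $r>0$, there is a connected compact orientable hyperbolic 3-manifold $Q$ with totally geodesic boundary homeomorphic to $\bigsqcup_j\partial M_j$. To obtain it, drill suitable arcs from a connected sum of handlebodies, using \cite[Theorem 1.1]{My}. Glue the $M_j$ to $Q$ to get a closed orientable Haken manifold. The boundary subgroups of $\pi_1Q$ form a malnormal family, so the argument of Step 2 in Section \ref{s:proof} shows that the fundamental group $\Gamma$ of this manifold contains no $\Z^2$. Thus $\Gamma\in\mc H$, and $\Gamma$ contains every $\pi_1M_j$. Conjugating these subgroups by distinct free generators gives the embedding in $\Gamma*F'$.

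Finally, $\Gamma*F'$ embeds in $\Gamma*\langle t\rangle$, and it is well known that $\Gamma$ discriminates this group. Given finitely many non-trivial reduced words, choose a loxodromic $\gamma\in\Gamma$ whose pair of fixed points is moved off itself by every non-trivial coefficient of these words. This is possible because such pairs are dense in $S^2\times S^2$. By ping-pong, the retraction $t\mapsto\gamma^k$ kills none of the words when $k$ is large.
\end{proof}

Theorem \ref{short} now follows from Theorem \ref{factor}, Lemma \ref{enumerate} and Proposition \ref{residual}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $G=\langle\bar x\mid u_1,\dots,u_k\rangle$. A solution of the system in a group is a homomorphism from $G$ to that group which kills none of $v_1,\dots,v_l$. Compute the models $K_1,\dots,K_n$ of Theorem \ref{factor}.

A solution in a Kleinian group factors through some $K_i$, and so gives a solution in $K_i$. By Proposition \ref{residual}, a solution in $K_i$ gives a solution in a member of $\mc H$. The system is therefore solvable in a Kleinian group if and only if it is solvable in one of $K_1,\dots,K_n$. This is decidable by Lemma \ref{enumerate} and Theorem \ref{dahmani}(2).

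If the answer is positive, enumerate closed orientable hyperbolic 3-manifolds together with tuples in their fundamental groups. Test each tuple, using the solution of the word problem, until a solution appears.
\end{proof}

The negation of a universal sentence is a finite disjunction of systems as in Theorem \ref{main}. So the universal theory of the class of Kleinian groups is decidable, and it equals that of $\mc H$.

\begin{proof}[Proof of Corollary \ref{quotient}]
A torsion-free discrete subgroup of $\PSL$ is non-elementary exactly when it is non-abelian. For each pair of generators $x,y$, apply Theorem \ref{main} to the relators together with the inequation $[x,y]\ne1$.
\end{proof}

\appendix
\section{All 3-manifold groups}

The encoding below is the classical one for nilpotent groups; compare Roman'kov \cite{Rom}.

\begin{proposition}
An algorithm deciding whether a system of equations and inequations has a solution in the fundamental group of some closed orientable 3-manifold would decide whether a system of polynomial equations has a rational solution.
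\end{proposition}

\begin{proof}
Write the polynomial system using equations of the forms $\lambda=1$, $\lambda+\mu=\nu$ and $\lambda\mu=\nu$. Take group variables $a,b$, and variables $x_\lambda,y_\lambda$ for each unknown $\lambda$. Require that all triple commutators of the variables be trivial, that $[a,b]^2\ne1$, and that
\[
[x_\lambda,a]=[y_\lambda,b]=1,\qquad [x_\lambda,b]=[a,y_\lambda].
\]
Translate the three forms of equation into
\[
x_\lambda=a,\qquad [x_\lambda x_\mu,b]=[x_\nu,b],\qquad [x_\lambda,y_\mu]=[x_\nu,b].
\]

In the rational Heisenberg group, the commutator is the determinant on the abelianization $\Q^2$. There $a,b$ form a basis, and the equations say that $x_\lambda\equiv\lambda a$ and $y_\lambda\equiv\lambda b$ for a rational solution of the polynomial system. Conversely, every rational solution arises in this way. A solution in the rational Heisenberg group generates a lattice, which is the fundamental group of a closed orientable Nil manifold.

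Now consider a solution in any closed orientable 3-manifold group. It generates a nilpotent group of class two which, by Scott's core theorem, is the fundamental group of a compact orientable 3-manifold. If this group were finite, its Sylow subgroups would be cyclic or quaternion of order eight, and then $[a,b]^2=1$. So it is infinite, freely indecomposable and not cyclic. It is therefore torsion-free of cohomological dimension at most three. Being non-abelian and nilpotent, it embeds in the rational Heisenberg group.
\end{proof}

\end{document}
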